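\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\me}{\mathrm e}
\newcommand{\cG}{\mathcal G}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Universality of Entire Eigenvectors of Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
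We consider real symmetric or complex Hermitian $N\times N$ Wigner matrices with bounded moments. We prove that any fixed number of eigenvectors, taken anywhere in the spectrum and with all of their $N$ components, can be coupled to a Haar distributed frame up to an error $N^{-D}$, for arbitrary $D$. In the same sense they are asymptotically independent of their eigenvalues. No moment matching, smoothness or level repulsion is assumed; in particular, the entries may be random signs. If the entries have mildly regular densities, the eigenvectors are asymptotically Haar distributed in total variation. The statement is false for matrices with a variance profile.
\end{abstract}

\section{Introduction}

The eigenvectors of the Gaussian orthogonal and unitary ensembles are Haar distributed and independent of the eigenvalues. Other Wigner matrices have no such symmetry, but their eigenvectors are expected to behave in the same way; see the survey \cite{OVW}. Knowles and Yin \cite{KY} proved universality for finitely many eigenvector components, jointly with eigenvalues. They needed two matching moments at the edge and four in the bulk. A related four moment theorem is due to Tao and Vu \cite{TV2}.

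Bourgade and Yau \cite{BY} removed the moment matching by means of the eigenvector moment flow. Further statistics have since been treated one at a time: joint laws of projections \cite{MY,BL}, quadratic forms \cite{CES}, and extreme components \cite{BBS,Os,BL}. For the joint law of many components, the best result we know is that of Benigni and Lopatto \cite{BL}. It covers $N^{1/4-\epsilon}$ components of one eigenvector, provided that the entries have smooth densities.

In this paper we determine the asymptotic joint law of all $N$ components, for arbitrary entry distributions. We do not analyse a dynamics of the eigenvectors. Instead we show directly that their law is almost invariant under rotations.

\subsection{Setup}

Let $\F=\R$ and $\beta=1$, or $\F=\mathbb C$ and $\beta=2$.

\begin{definition}\label{def:wigner}
A \emph{Wigner matrix} is a self-adjoint matrix $H=N^{-1/2}X$ over $\F$ whose entries $(x_{ij})_{i\le j}$ are independent and centred and satisfy the following conditions, with constants $\mu_p$ independent of $N$.
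\begin{description}
\item[(A)] For $i\ne j$ we have $\E|x_{ij}|^2=1$, and also $\E x_{ij}^2=0$ if $\beta=2$.
\item[(B)] The variance $\E x_{ii}^2\in[0,\mu_0]$ does not depend on $i$.
\item[(C)] For all $i,j$ and $p\ge3$ we have $\E|x_{ij}|^p\le\mu_p(\E|x_{ij}|^2)^{p/2}$.
\end{description}
\end{definition}

The laws of the entries may depend on $i$, $j$ and $N$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, and let $u_1,\dots,u_N$ be orthonormal eigenvectors, multiplied by independent uniform signs ($\beta=1$) or phases ($\beta=2$). For indices $\alpha_1<\dots<\alpha_k$ we put
\[
\lambda:=(\lambda_{\alpha_1},\dots,\lambda_{\alpha_k}),\qquad U:=(u_{\alpha_1},\dots,u_{\alpha_k})\in\F^{N\times k}.
\]
A \emph{Haar frame} consists of the first $k$ columns of a Haar distributed orthogonal or unitary matrix. We write $|\cdot|$ for the Euclidean norm of vectors and matrices, and $\|\cdot\|$ for the operator norm.

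\subsection{Results}

\begin{theorem}[Universality of entire eigenvectors]\label{t1}
There is an absolute constant $c_0>0$ with the following property. Fix $k\in\mathbb N$ and $D\ge1$. Let $H$ be a Wigner matrix with $N\ge N_0(k,D,(\mu_p))$, and let $\alpha_1<\dots<\alpha_k$ be arbitrary. Let $\lambda'$ have the law of $\lambda$, and let $U'$ be a Haar frame independent of $\lambda'$. Then $(\lambda,U)$ and $(\lambda',U')$ can be coupled so that
\[
\P\bigl(|\lambda-\lambda'|+|U-U'|>N^{-D}\bigr)\le N^{-c_0}.
\]
\end{theorem}

For discrete entries the law of $U$ is singular with respect to Haar measure, so some positive tolerance is necessary. It can be dropped under a weak regularity assumption.

\begin{theorem}[Universality in total variation]\label{t2}
Suppose in addition that each $x_{ij}$, $i\le j$, has a density $f_{ij}$ on $\F$ (on $\R$ if $i=j$), and that $\|f_{ij}(\cdot+y)-f_{ij}\|_{L^1}\le N^{C_1}|y|^{1/C_1}$ for some fixed $C_1$ and all $y$. Then $d_{\rm TV}(U,U')\le 2N^{-c_0}$ for large enough $N$.
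\end{theorem}

Theorem \ref{t1} implies that
\begin{equation}\label{test}
|\E\,\theta(\lambda,U)-\E\,\theta(\lambda',U')|\le3N^{-c_0}
\end{equation}
for every function $\theta$ that is bounded by $1$ and has Lipschitz constant at most $N^{D-1}$. Thus questions about $U$ reduce to computations with Haar measure. The following examples hold for every index $\alpha$ and every deterministic orthonormal basis.
\begin{enumerate}
\item Any $o(N)$ components of $\sqrt N u_\alpha$ are asymptotically independent Gaussians, by \cite{DF}. This holds in the sense of \eqref{test}, and in total variation under the assumption of Theorem \ref{t2}. The range $o(N)$ is optimal even for the Gaussian ensembles.
\item The largest component of $u_\alpha$ has Gumbel fluctuations. In the standard basis and for subexponential entries this was proved in \cite{BL}; see also \cite{BBS,Os}.
\item If $A$ is deterministic, self-adjoint over $\F$ and traceless, and $|A|/\|A\|\to\infty$, then $\sqrt{\beta/2}\,N u_\alpha^*Au_\alpha/|A|$ is asymptotically standard normal; compare \cite{CES}.
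\item All of these statistics are asymptotically independent of any fixed number of eigenvalues. For finitely many components, such independence was obtained in \cite{KY}, in the bulk under four moment matching.
\end{enumerate}

\begin{remark}
Theorem \ref{t1} does not extend to the generalized Wigner matrices of \cite{KY}. Let $N$ be even, let $\Sigma$ be a traceless diagonal matrix with entries $\Sigma_i=\pm1$, and let $\E|x_{ij}|^2=1+\mu\Sigma_i\Sigma_j$ with $0<\mu<1$. Then
\[
\E\sum_{\alpha,\alpha'}(\lambda_\alpha-\lambda_{\alpha'})^2|u_\alpha^*\Sigma u_{\alpha'}|^2=\E|H\Sigma-\Sigma H|^2=2(1-\mu)N.
\]
If the theorem held for $k=2$, then $N|u_\alpha^*\Sigma u_{\alpha'}|^2$ would converge in law, uniformly in $\alpha\neq\alpha'$, to a variable with mean one. By eigenvalue rigidity \cite{EYY} and Fatou's lemma, the left-hand side would then be at least $(2-o(1))N$.
\end{remark}

\begin{remark}
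The proof gives $c_0=10^{-5}$. We do not obtain the optimal exponent, and we do not let $k$ grow. Thus our theorems do not contain the results of \cite{BL} on nearly optimal rates, on growing numbers of eigenvectors, or on variance profiles. Nor do they contain the results of \cite{Os} on the whole eigenbasis.
\end{remark}

\subsection{Outline of the proof}

We replace the point mass at $(\lambda,U)$ by a density $q(H,\cdot)$ of very small width. It is the product of a narrow Gaussian in the variable $HV-VE$ and a Jacobian. This is a smoothed Kac--Rice formula; exact formulas of this type are used for eigenvectors in \cite{Fy,Os}. The main estimate, Proposition \ref{sharp}, says that although $q$ is very rough, each derivative in an entry of $X$ costs only about $N^{-1/2}$ \emph{after taking the expectation}.

Given this estimate, the proof has three steps. In a first step we add a small Gaussian component to $H$, as in \cite{BY}. In a second step we differentiate $\E q$ along rotations and apply a cumulant expansion \cite{KKP}. The second cumulants cancel, and the third cumulants are controlled by flipping the signs of a few rows. The Poincar\'e inequality on the rotation group then shows that $\E q$ is almost invariant. In a third step we construct the coupling. (Invariance under rotations of finitely many coordinates also appears in the recent work \cite{ER} on eigenvalues.)

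The main estimate is proved in Section \ref{sec:sharp} by a recursion, which starts from a rough bound with a gain $N^{-1/200}$ per derivative. For discrete entries the rough bound is an arithmetic statement, proved in Section \ref{sec:rough} by Fourier analysis on a small block of $X$. It holds only for generic $V$. That the eigenvectors are generic is not an input; it follows at the end from conservation of mass.

\medskip\noindent
{\bf Conventions.} We fix
\[
K:=N^{1/10000},\quad \eta:=(NK)^{-1},\quad \gamma:=1/200,\quad \nu:=N^{-\gamma},\quad \zeta:=K^2N^{-1/2},\quad \sigma:=N^{-D-100}.
\]
The constants $C$ and $c$ may depend on $k$, $D$, $(\mu_p)$ and the orders of the derivatives involved, and $N$ is always large. An event has \emph{very high probability} if its complement has probability $O(N^{-D'})$ for every $D'$. We write $\ip AB:=\re\tr A^*B$ and $\|A\|_1:=\sum_{i,j}|A_{ij}|$.

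\section{Local semicircle law and other tools}

Let $G(z):=(H-z)^{-1}$. Our only input from random matrix theory is the following consequence of the local semicircle law.

\begin{theorem}[\cite{EYY,EKYY}]\label{lsc}
Let $H$ be a Wigner matrix and $\epsilon>0$. With very high probability, $\|H\|\le3$ and $\sup_{E\in\R}\max_{i,j}|G_{ij}(E+\ii/N)|\le N^\epsilon$.
\end{theorem}

The cited results apply after multiplying $H$ by $1+O(1/N)$, and they bound $G_{ij}$ for $\im z\ge N^{-1+\epsilon/2}$. The extension to $\im z=1/N$ is as in \cite[Lemma 5.1]{KY}.

\begin{definition}
A self-adjoint matrix $H$ is \emph{regular} if $\|H\|\le4$ and $|G_{ij}(E+\ii/N)|\le K$ for all $i,j,E$. It is \emph{stable} if every self-adjoint $H'$ with $\|H'-H\|_1\le N^{-1/5}$ is regular.
\end{definition}

By the resolvent identity, with very high probability all matrices within $\|\cdot\|_1$-distance $N^{-1/5}$ of a Wigner matrix are stable. For regular $H$ we have
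\begin{equation}\label{deloc}
|u_\alpha(i)|^2\le K/N,\qquad \sum_{\alpha:\,|\lambda_\alpha-E|\le1/N}|u_\alpha(i)|^2\le2K/N .
\end{equation}
The next lemma uses the interlacing argument of \cite{NTV}.

\begin{lemma}\label{gap}
For every $\alpha$ we have $\P\bigl(\sum_{\alpha'\ne\alpha}(\lambda_{\alpha'}-\lambda_\alpha)^{-2}>\eta^{-2}/2\bigr)\le K^{-1/3}$.
\end{lemma}

\begin{proof}
With very high probability, \eqref{deloc} holds for $H$ and its minors with $K':=K^{1/10}$ in place of $K$. The sum is then at most $CK'(g^{-2}+N^2)$, where $g$ is the smallest gap adjacent to $\lambda_\alpha$. So it suffices to bound the probability that $\lambda_{\alpha+1}-\lambda_\alpha\le K^{-1/2}/N$, for any $\alpha<N$.

Remove the $i$-th row and column of $H$. Let $w$ be the $\alpha$-th eigenvector of this minor, and $h$ the removed column without its diagonal entry. The eigenvalue equation and interlacing give $|u_\alpha(i)|\,|w^*h|\le\lambda_{\alpha+1}-\lambda_\alpha$. At least $N/(2K')$ indices $i$ satisfy $|u_\alpha(i)|^2\ge1/(2N)$. Since $w$ and $h$ are independent, the Berry--Esseen theorem gives $\P(|w^*h|\le2(KN)^{-1/2})\le CK^{-1/2}$ for each $i$. By Markov's inequality the probability in question is at most $CK'K^{-1/2}$.
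\end{proof}

Let $(T_e)$ be the orthonormal basis of the self-adjoint matrices formed by $\mathbf e_i\mathbf e_i^*$, by $(\mathbf e_i\mathbf e_j^*+\mathbf e_j\mathbf e_i^*)/\sqrt2$ and, if $\beta=2$, by $\ii(\mathbf e_i\mathbf e_j^*-\mathbf e_j\mathbf e_i^*)/\sqrt2$. We call $i,j$ the \emph{endpoints} of $e$. We write $x_e:=\ip{T_e}X$ and $\partial_e:=\partial/\partial x_e$, and $\partial_Z$ for the derivative with respect to $X$ in the direction $Z$. The off-diagonal coordinates $x_e$ are uncorrelated and have variance $2/\beta$.

Let $\Gamma$ be independent of $X$, with independent $\mathcal N(0,2/\beta)$ coordinates, and set
\[
X_s:=\sqrt{1-s}\,X+\sqrt s\,\Gamma,\qquad s_0:=N^{-3/4}.
\]
Then $N^{-1/2}X_s$ is a Wigner matrix. A \emph{frozen version} of $X_s$ is obtained by replacing one entry of $X$, and its conjugate, by a deterministic value of modulus at most $K$.

\begin{lemma}\label{gu}
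Let $\sqrt NH$ be $X_s$ or a frozen version of it. Then $\max_{\alpha,i}|(\Gamma u_\alpha)(i)|\le K$ with very high probability.
\end{lemma}

\begin{proof}
Let $g$ and $h$ be the $i$-th columns of $N^{-1/2}\Gamma$ and $H$, with the $i$-th components deleted. Let $G'$ be the Green function of the corresponding minor. Schur's formula gives
\[
g^*Gg=g^*G'g+G_{ii}\,(g^*G'h)(h^*G'g).
\]
The vector $h$ is the sum of $\sqrt s\,g$ and an independent vector, and both are independent of $G'$. By Theorem \ref{lsc} and the large deviation bounds for linear, bilinear and quadratic forms in independent variables \cite{EKYY}, every factor is $O(N^\epsilon)$ at $z=E+\ii/N$ with very high probability. A grid argument makes this uniform in $E$. The claim follows from $|g^*u_\alpha|^2\le N^{-1}\im g^*G(\lambda_\alpha+\ii/N)g$.
\end{proof}

Finally, let $x$ be an entry of $X$, regarded as a real vector, and let $f$ be smooth with derivatives of polynomial growth. For any $\ell\ge3$ we have
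\begin{align}
\E\,x_ef(x)&=\sum_{r=1}^\ell\frac1{r!}\sum_{e_1,\dots,e_r}\kappa_{ee_1\cdots e_r}\,\E\,\partial_{e_1}\cdots\partial_{e_r}f(x)+R,\label{cum}\\
\E f(-x)-\E f(x)&=\sum_{r=3}^\ell\sum_{e_1,\dots,e_r}c_{e_1\cdots e_r}\,\E\,\partial_{e_1}\cdots\partial_{e_r}f(x)+R'.\label{flip}
\end{align}
Here the $\kappa$ are the joint cumulants, and the $c$ are the bounded coefficients of the formal series $\E\me^{-z\cdot x}/\E\me^{z\cdot x}$. Both formulas are exact for polynomials of degree at most $\ell$. By Taylor's theorem, $R$ and $R'$ are therefore sums of integrals of $(\ell+1)$-st derivatives of $f$ against signed measures that do not depend on $f$ and have bounded moments. For $\Gamma$, formula \eqref{cum} is exact with the term $r=1$ alone.

\section{Proof of Theorem \ref{t1}}

\subsection{A smooth density}

Let $\Omega$ be the set of pairs $\omega=(E,V)$, where $E=\operatorname{diag}(E_1,\dots,E_k)$ is real and the columns of $V\in\F^{N\times k}$ satisfy $1\le|v_a|\le1+\sigma$. Integrals over $\Omega$ are taken with respect to Lebesgue measure. Put
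\[
W:=\sqrt N\,V,\qquad Y:=N(HV-VE)=XW-\sqrt N\,WE,
\]
and denote their rows by $W_j,Y_j\in\F^k$. Let $\delta_1$ be the centred Gaussian density on $\F^k$ with variance $\sigma^2$ in each real coordinate, and let $\delta:=\prod_j\delta_1(Y_j)$.

Fix a smooth function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. With $c_\sigma:=N(2\pi\sigma^2)^{(\beta-1)/2}/(2\pi^{\beta-1}\sigma)$, define
\begin{gather*}
J_a:=c_\sigma\prod_{\alpha\ne\alpha_a}\bigl(N|\lambda_\alpha-E_a|\bigr)^\beta,\qquad Q_a:=\eta^2\sum_{\alpha\ne\alpha_a}(\lambda_\alpha-E_a)^{-2},\\
\Phi:=\prod_aJ_a\,\chi(Q_a)\,\chi\Bigl(\frac{20(\lambda_{\alpha_a}-E_a)}\eta\Bigr),\qquad
\wt\Phi:=\prod_aJ_a\,\mathbf 1(Q_a\le4)\,\mathbf 1\bigl(|\lambda_{\alpha_a}-E_a|\le\eta/8\bigr).
\end{gather*}
The cutoff in $Q_a$ goes back to \cite{TV1}. We set $q:=\delta\Phi$ and $\wt q:=\delta\wt\Phi$. For orthogonal or unitary $O$ we have
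\begin{equation}\label{cov}
q(OXO^*,E,OV)=q(X,E,V).
\end{equation}
Let $\mathcal N(H)$ be the set of $\omega$ with $|E_a-\lambda_{\alpha_a}|\le\sigma$ and $\operatorname{dist}(v_a,\F u_{\alpha_a})\le N\sigma$ for all $a$.

\begin{lemma}\label{kernel}
The following statements hold for deterministic $H$.
\begin{enumerate}
\item[(i)] We have $\int\wt q\le1+1/N$. If the sum in Lemma \ref{gap} is at most $\eta^{-2}/2$ for $\alpha=\alpha_1,\dots,\alpha_k$, then $\int q\ge1-1/N$. For fixed $m$, the integral of $(1+|Y|/\sigma)^m\wt q$ is at most $N^C$, and its integral over $\Omega\setminus\mathcal N(H)$ is at most $\me^{-N/4}$.
\item[(ii)] The function $\Phi$ is smooth in $X$, and $|\partial_{f_1}\cdots\partial_{f_p}\Phi(H)|\le N^C\wt\Phi(H)$. If $H$ is regular and $\|H-H'\|_1\le N^{-1/5}$, then $|\partial_{f_1}\cdots\partial_{f_p}\Phi(H)|\le C\zeta^p\,\wt\Phi(H')$.
\item[(iii)] For $\kappa\ge0$ on $\F^k$, put $\kappa^\sharp(y):=\sup_{|z|\le\sigma/N^2}\kappa(y+z)$. If $\kappa_1,\dots,\kappa_N$ do not depend on $\omega$, then
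\[
\int\wt\Phi\prod_j\kappa_j(Y_j)\,\dd\omega\le N^C\prod_j\|\kappa_j^\sharp\|_{L^1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functions $q$ and $\wt q$ factorize over $a$, so we may take $k=1$ and $\alpha=\alpha_1$. Write $v=(v_\alpha,v_\perp)$ in the eigenbasis. Then
\[
\delta J_1=c_\sigma(2\pi\sigma^2)^{-\beta/2}\exp\Bigl(-\frac{N^2(\lambda_\alpha-E)^2|v_\alpha|^2}{2\sigma^2}\Bigr)\,p_E(v_\perp),
\]
where $p_E$ is the probability density under which $Y_\perp/\sigma$ is a standard Gaussian vector. On the support of $\wt\Phi$ its variances are at most $4K^2\sigma^2$, so $|v_\perp|>N\sigma$ has probability at most $\me^{-N}$. If $|v_\perp|\le N\sigma$, then $v_\alpha$ ranges over a shell of volume $2\pi^{\beta-1}\sigma(1+O(N^2\sigma))$, on which $|v_\alpha|=1+O(\sigma)$. The integral over $E$ is asymptotic to $\sqrt{2\pi}\,\sigma/N$, and the region $|E-\lambda_\alpha|>\sigma$ contributes at most $\me^{-N^2/4}$. All claims follow.

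(ii) Let $H$ be in the support of $\Phi$. The circle $|z-E_a|=\eta/4$ encloses only the eigenvalue $\lambda_{\alpha_a}$ and has distance at least $\eta/8$ from the spectrum. Let $g$ be the maximum of all $|G_{ij}(z)|$ on it. Then $g\le8/\eta$, and $g\le CK^2$ for regular $H$ by \eqref{deloc}.

For a complex matrix $\Delta$ with $g\|\Delta\|_1\le1/10$, the function $f(z):=\log\det(1+\Delta G(z))$ is analytic in $\Delta$ and is $O(g\|\Delta\|_1)$ on the circle. By Rouch\'e's theorem $H+\Delta$ has exactly one eigenvalue inside. Denoting its eigenvalues by $\lambda^\Delta_\alpha$, we get for $w$ near $E_a$
\[
\lambda^\Delta_{\alpha_a}-\lambda_{\alpha_a}=-\frac1{2\pi\ii}\oint f(z)\,\dd z,\qquad
\log\prod_{\alpha\ne\alpha_a}\frac{\lambda^\Delta_\alpha-w}{\lambda_\alpha-w}=\frac1{2\pi\ii}\oint\frac{f(z)}{z-w}\,\dd z .
\]
Two derivatives in $w$ give the change of $Q_a$. Hence $\lambda_{\alpha_a}/\eta$, $\log J_a$ and $Q_a$ extend analytically in $\Delta$ and change by $O(g\|\Delta\|_1)$. The claims follow from this and Cauchy's estimates.

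(iii) Fix $E$ with $\wt\Phi\neq0$. Move each $E_a$ by at most $\sigma/N^4$ so that its distance from $\lambda_{\alpha_a}$ is at least $\sigma/N^4$. This changes $Y$ by at most $\sigma/N^2$. The linear map $V\mapsto Y$ now has Jacobian at least $N^{-C}\wt\Phi$. Change variables and integrate over $E$.
\end{proof}

A function on $\Omega$ is called \emph{negligible} if its $L^1$ norm is $O(N^{-D'})$ for every $D'$. We write $f\preceq g$ on $\Omega'$ if $(|f|-g)_+\mathbf 1_{\Omega'}$ is negligible. Let $\Omega_0$ be the set of $\omega\in\Omega$ with
\begin{equation}\label{Omega0}
\|E\|\le5,\qquad\|V^*V-1\|\le N^2\sigma,\qquad\max_j|W_j|\le K.
\end{equation}
It contains $\mathcal N(H)$ for regular $H$. By (i) and (ii), in the expectation of any product of a derivative of $\delta$ and a derivative of $\Phi$ we may restrict to an event of very high probability, and to $\omega\in\mathcal N(H)\subset\Omega_0$, with a negligible error. We use this throughout.

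Let $D_Z\delta$ denote the derivative of $\delta$ with respect to $Y$ in the direction $ZW$, and let $D_e:=D_{T_e}$. Thus $\partial_eq=(D_e\delta)\Phi+\delta\,\partial_e\Phi$. Put
\[
\rho_s:=\E\,q(X_s),\qquad\wt\rho_s:=\E\,\wt q(X_s).
\]
The group $\mathrm{SO}(N)$ (for $\beta=1$) or $\mathrm{SU}(N)$ (for $\beta=2$) acts on $\Omega$ by $O\omega:=(E,OV)$, and preserves $\dd\omega$. We denote the Haar average of a function $\rho$ by $\bar\rho$.

\begin{lemma}[Rough bound]\label{rough}
There is a set $\cG\subset\Omega_0$, depending on the law of $X$, with the following properties.
\begin{enumerate}
\item[(i)] If $\omega$ satisfies the first two conditions in \eqref{Omega0} and $O$ is Haar distributed, then $O\omega\in\cG$ with very high probability.
\item[(ii)] Suppose that {\rm(a)} $s=s_0$ and $\Omega'=\Omega$, or that {\rm(b)} $0\le s\le s_0$ and $\Omega'=\cG$. Then for $X_s$ and its frozen versions, and for fixed $m,p\ge0$,
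\[
\int_{\Omega'}\bigl|\E\bigl[(D_{e_1}\cdots D_{e_m}\delta)\,\partial_{f_1}\cdots\partial_{f_p}\Phi\bigr]\bigr|\le C\nu^m\zeta^p .
\]
\end{enumerate}
\end{lemma}

In particular, if we apply \eqref{cum} or \eqref{flip} to one of these products, the remainder has norm $O(\nu^\ell\zeta^p)$ in $L^1(\Omega')$. Indeed, values $|x|\le K$ in the remainder correspond to frozen versions, and larger values are negligible. Since $\ell$ is arbitrary, such remainders can be ignored, even after summing polynomially many of them.

\begin{proposition}[Sharp bound]\label{sharp}
In both cases {\rm(a)} and {\rm(b)}, for fixed $m\ge1$,
\[
\E\,\partial_{e_1}\cdots\partial_{e_m}q(X_s)\preceq(K^9N^{-1/2})^m\,\wt\rho_s\qquad\text{on }\Omega'.
\]
\end{proposition}

These two results are proved in Sections \ref{sec:sharp} and \ref{sec:rough}. We first show how they imply the theorem.

\subsection{The three steps}

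\begin{lemma}\label{step1}
We have $\int_\cG|\rho_0-\rho_{s_0}|\le K^{60}N^{-1/4}$.
\end{lemma}

\begin{proof}
We have
\[
\partial_s\rho_s=\frac12\sum_e\E\Bigl[\Bigl(\frac{\Gamma_e}{\sqrt s}-\frac{x_e}{\sqrt{1-s}}\Bigr)\partial_eq(X_s)\Bigr].
\]
Apply \eqref{cum}. The second cumulants cancel off the diagonal. There remain $N$ terms with two derivatives and $O(N^2)$ terms with three or more. By Proposition \ref{sharp}, $\int_\cG|\partial_s\rho_s|\le K^{60}N^{1/2}$. Now integrate over $s\in[0,s_0]$.
\end{proof}

\begin{lemma}\label{step2}
We have $\int_\Omega|\rho_{s_0}-\bar\rho_{s_0}|\le K^{60}N^{-1/12}$.
\end{lemma}

\begin{proof}
We drop the index $s_0$, and let $x_e$ denote the coordinates of $X_{s_0}$. Let $A$ range over the standard orthonormal basis of the skew-adjoint matrices, and put $L_A\rho(\omega):=\frac{\dd}{\dd t}\rho(\me^{tA}\omega)|_{t=0}$. The groups $\mathrm{SO}(N)$ and $\mathrm{SU}(N)$ have Ricci curvature at least $cN$ \cite[Appendix F]{AGZ}. By \cite{BaL} they therefore satisfy $\int|f-\int f|\le CN^{-1/2}\int|\nabla f|$ with respect to Haar measure. Applying this on each orbit gives
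\begin{equation}\label{poinc}
\int|\rho-\bar\rho|\le CN^{-1/2}\int\Bigl(\sum_A|L_A\rho|^2\Bigr)^{1/2}.
\end{equation}

Fix $A$, supported on $\{i,l\}\times\{i,l\}$. By \eqref{cov},
\[
L_A\rho=\sum_{e,f}c_{ef}\,\E[x_e\partial_fq],\qquad c_{ef}:=\ip{T_f}{[T_e,A]}=-c_{fe}.
\]
Apart from $O(1)$ pairs inside $\{i,l\}$, the coefficient $c_{ef}$ vanishes unless both $e$ and $f$ join $\{i,l\}$ to the same index $j\notin\{i,l\}$. Apply \eqref{cum}. Since $\sum_{e,f}c_{ef}\partial_e\partial_f=0$, only $O(1)$ terms with two derivatives survive; they come from the diagonal variances. There are $O(N)$ terms of each order four or higher. Hence
\begin{equation}\label{LA}
L_A\rho-t_A\preceq CK^{36}N^{-1}\wt\rho,\qquad t_A:=\sum_{j\ne i,l}t_j,\qquad t_j\preceq CK^{27}N^{-3/2}\wt\rho .
\end{equation}
Here $t_j$ is a linear combination, with bounded deterministic coefficients, of $O(1)$ terms $\E\,\partial_{e_1}\partial_{e_2}\partial_{e_3}q$ in which each $e_r$ joins $j$ to $\{i,l\}$.

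To find cancellation in $t_A$, take a set $S$ disjoint from $\{i,l\}$ with $|S|\le N^{1/3}$. Let $\Sigma$ be diagonal, with signs $\Sigma_j$ for $j\in S$ and with ones elsewhere. For $j\in S$, \eqref{cov} gives $t_j(\Sigma\omega)=\Sigma_j\,t_j^\Sigma(\omega)$. Here $t_j^\Sigma$ has the same coefficients as $t_j$, but $X$ is replaced by $\Sigma X\Sigma$ in the expectation.

We pass from $X$ to $\Sigma X\Sigma$ by changing the signs of at most $N|S|$ entries, one at a time. All intermediate matrices satisfy Definition \ref{def:wigner}. By \eqref{flip}, each change produces only terms with at least six derivatives of $q$. So case (a) of Proposition \ref{sharp} gives $\int|t_j^\Sigma-t_j|\le CK^{54}|S|N^{-2}$. Averaging over independent uniform signs, we find
\[
\int\Bigl|\sum_{j\in S}t_j\Bigr|\le\int\Bigl(\sum_{j\in S}t_j^2\Bigr)^{1/2}+CK^{54}|S|^2N^{-2}\le CK^{54}N^{-4/3}.
\]
Summing over $O(N^{2/3})$ such sets yields $\int|t_A|\le CK^{54}N^{-2/3}$. We also have $t_A\preceq CK^{27}N^{-1/2}\wt\rho$. Up to negligible errors, the Cauchy--Schwarz inequality therefore gives
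\[
\int\Bigl(\sum_At_A^2\Bigr)^{1/2}\le C\Bigl(K^{27}N^{-1/2}\sum_A\int|t_A|\Bigr)^{1/2}\le CK^{41}N^{5/12}.
\]
Together with \eqref{poinc} and \eqref{LA} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemmas \ref{gap} and \ref{kernel}, $\int\rho_s=1+O(K^{-1/3})$. By Lemma \ref{rough}(i), $\bar\rho_{s_0}$ is negligible outside $\cG$. Lemmas \ref{step1} and \ref{step2} give $\int_\cG|\rho_0-\bar\rho_{s_0}|\le K^{-1/3}$. Comparing total masses, we conclude that $\rho_0$ has mass $O(K^{-1/3})$ outside $\cG$. Thus $\rho_0$ is within $O(K^{-1/3})$ in $L^1(\Omega)$ of an invariant function, and so
\begin{equation}\label{inv}
\int|\rho_0-\bar\rho_0|\le CK^{-1/3}.
\end{equation}

Given $H$, sample $\omega$ from the subprobability density $q/(1+1/N)$. With probability $1-O(K^{-1/3})$ this succeeds and $\omega\in\mathcal N(H)$. In that case choose the phase of $u_{\alpha_a}$ so that $u_{\alpha_a}^*v_a>0$; otherwise choose uniform phases. Since $q$ is invariant under a change of the phase of each $v_a$, these phases are independent and uniform given $H$. We have thus coupled $(\lambda,U)$ to $\omega$ at distance $O(N\sigma)$, with probability $1-O(K^{-1/3})$.

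Let $O$ be an independent Haar distributed rotation. Then $(\lambda,OU)$ has the law of $(\lambda',U')$, and it is coupled to $O\omega$ in the same way. By \eqref{inv}, the laws of $\omega$ and $O\omega$ are at total variation distance $O(K^{-1/3})$. Gluing the three couplings completes the proof.
\end{proof}

\section{From rough to sharp bounds}\label{sec:sharp}

In this section we prove case (a) of Lemma \ref{rough}(ii), and we deduce Proposition \ref{sharp} from Lemma \ref{rough}. Both arguments exploit that $\delta$ depends on $X$ only through $XW$, so that a derivative in one entry can be spread over many entries.

Fix $\omega\in\Omega_0$ and $e$. Let $P:=VV^*$, let $P_0$ be the orthogonal projection onto the range of $V$, and define
\[
Z':=2T_e-PT_eP,\qquad Z:=\tfrac12(Z'P+PZ'),\qquad Z_0:=T_eP_0+P_0T_e-P_0T_eP_0 .
\]
Then $Z_0W=T_eW$, so that $D_{Z_0}=D_e$. Moreover, \eqref{Omega0} gives $\|Z-Z_0\|_1\le N^5\sigma$ and $|P_{ij}|\le K^2/N$. The coordinates of $Z$ and $Z_0$ are therefore bounded by numbers $z_f$ that do not depend on $\omega$: we may take $z_f=CK^2/N$ if $f$ shares an endpoint with $e$, and $z_f=CK^4/N^2$ otherwise. Thus
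\begin{equation}\label{zf}
\sum_fz_f\le CK^4,\qquad\sum_{f\text{ diagonal}}z_f+\sum_fz_f^2\le CK^4/N .
\end{equation}
The rows of $Z'W$ are $O(K)$ at the endpoints of $e$, and $O(K^3/N)$ elsewhere. Finally, for every self-adjoint matrix $B$,
\begin{equation}\label{dual}
N\ip ZB=\ip{Z'W}{BW}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{rough}(ii), case (a)]
Let $Z_r$ be the matrix $Z_0$ associated with $e_r$, and let $\Psi:=\partial_{f_1}\cdots\partial_{f_p}\Phi$. Gaussian integration by parts gives
\[
\E[(D_{e_1}\cdots D_{e_m}\delta)\Psi]=\E\Bigl[\delta\prod_{r=1}^m\Bigl(\frac{\beta\ip{Z_r}\Gamma}{2\sqrt s}-\partial_{Z_r}\Bigr)\Psi\Bigr].
\]
By Lemma \ref{gu} we may assume that the rows of $\Gamma W$ are $O(K\sqrt N)$. Then \eqref{dual} gives $\ip{Z_r}\Gamma/\sqrt s=O(K^4N^{-1/8})$. A derivative that acts on such a factor produces $\ip{Z_r}{Z_{r'}}/s=O(K^4N^{-1/4})$. A derivative that acts on $\Psi$ costs $O(K^4\zeta)$, by Lemma \ref{kernel}(ii). So the integrand is $O(\nu^m\zeta^p\,\wt q)$, and we conclude using Lemma \ref{kernel}(i).
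\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Here $X$ stands for $X_s$. Call a function of the form
\[
A_m=\zeta^{-p}\,\E[F],\qquad F=(D_{e_1}\cdots D_{e_m}\delta)\,\partial_{f_1}\cdots\partial_{f_p}\Phi,
\]
a \emph{term of order $m$}. We compute $\E[\ip ZXF]$ in two ways.

First, \eqref{dual} gives
\[
\ip ZX=N^{-1}\ip{Z'W}Y+N^{-1/2}\ip{Z'W}{WE}.
\]
The last term is deterministic and $O(\zeta)$, because $W^*Z'W=O(K^2)$. To handle the first, we differentiate the identity $\ip{Z'W}Y\delta=-\sigma^2D_{Z'}\delta$ and obtain
\[
\ip{Z'W}Y\prod_rD_{e_r}\delta=-\sigma^2D_{Z'}\prod_rD_{e_r}\delta-\sum_r\ip{Z'W}{T_{e_r}W}\prod_{r'\ne r}D_{e_{r'}}\delta,
\]
where $\ip{Z'W}{T_{e_r}W}=O(K^2)$.

Second, apply \eqref{cum} to $\sum_fZ_f\,\E[x_fF]$. The second cumulants give $(2/\beta)\E\,\partial_ZF$, plus a diagonal correction with coefficients $O(z_f)$. The higher cumulants give terms with at least two further derivatives, also with coefficients $O(z_f)$. In $\partial_ZF$, the derivative of $\delta$ is $D_Z=D_e+D_{Z-Z_0}$.

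Now equate the two expressions and solve for the term containing $D_e$. By \eqref{zf}, every term of order $m+1$ equals, up to a remainder, a linear combination of terms of the orders
\[
m-1,\qquad m,\qquad m+1,\qquad m+i\quad(2\le i\le\ell),
\]
in which $p$ has grown by at most $\ell$. The coefficients are bounded by numbers independent of $\omega$, whose sums for these orders are respectively at most
\[
CK^4\zeta^2,\qquad CK^4\zeta,\qquad CK^4\zeta,\qquad CK^4 .
\]
The order $m-1$ is absent if $m=0$. The remainder is $O(K^4\nu^\ell)$ in $L^1(\Omega')$.

Put $\zeta_1:=K^5\zeta$. Let $b_{m,p}$ be the maximum of $\int_{\Omega'}(|A_m|-K\zeta_1^m\wt\rho_s)_+$ over all terms of order $m$ with at most $p$ derivatives of $\Phi$. Since
\[
CK^4\Bigl(\zeta^2\zeta_1^{m-1}+\zeta\zeta_1^m+\zeta\zeta_1^{m+1}+\sum_{i=2}^\ell\zeta_1^{m+i}\Bigr)\le\zeta_1^{m+1},
\]
we obtain, with $p':=p+\ell$,
\begin{equation}\label{rec}
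b_{m+1,p}\le CK^4\Bigl(\zeta^2b_{m-1,p'}+\zeta b_{m,p'}+\zeta b_{m+1,p'}+\sum_{i=2}^\ell b_{m+i,p'}+\nu^\ell\Bigr).
\end{equation}

By Lemma \ref{kernel}(ii), $b_{0,p}=O(N^{-D'})$ for every $D'$. By Lemma \ref{rough}, $b_{m,p}=O(\nu^m)$. Suppose that, for some $r\ge0$, we have $b_{m,p}=O(\nu^{m+r/2})$ for all fixed $m$ and $p$. Take $\ell\ge m+r+3$ in \eqref{rec}. Since $\zeta\le\nu^2$ and $K^4\le\nu^{-1/2}$, the same bound follows with $r+1$ in place of $r$. By induction, $A_m\preceq K\zeta_1^m\wt\rho_s$. The proposition now follows from Leibniz's rule.
\end{proof}

\section{Arbitrary entry distributions: proof of Lemma \ref{rough}}\label{sec:rough}

It remains to construct $\cG$ and to prove case (b). We use the parameters
\[
n:=\lfloor N^{17\gamma}\rfloor,\quad M:=\lfloor N^{22\gamma}\rfloor,\quad\vartheta:=N^{-2\gamma},\quad\tau:=N^{-5\gamma},\quad\tau':=N^{-8\gamma},\quad L:=N/\sigma,
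\]
and the sets $B_0:=\{1,\dots,n\}$ and $J:=\{n+1,\dots,n+M\}$. Elements of $\F^k$ are row vectors.

\subsection{Generic frames}

For $i\ne j$ and $\theta\in\F$, let
\[
\varphi_{ij}(\theta):=\E\,\me^{\ii\re(\bar x_{ij}\theta)},\qquad\psi_{ij}(\theta):=\bigl(1-|\varphi_{ij}(\theta)|^2\bigr)^{1/2}.
\]
If $x'$ is an independent copy of $x=x_{ij}$, then $2\psi_{ij}(\theta)^2=\E|\me^{\ii\re((\bar x-\bar x')\theta)}-1|^2$. Hence $\psi_{ij}$ is even and subadditive, and
\begin{equation}\label{psi}
\psi_{ij}(\theta)\le C(|\theta|\wedge1),\qquad\psi_{ij}(\theta)\ge c|\theta|\ \text{ for }|\theta|\le c,\qquad|\varphi_{ij}|\le\me^{-\psi_{ij}^2/2}.
\end{equation}
Let $c_1>0$ be a small constant. We define $\cG$ as the set of $\omega\in\Omega_0$ that satisfy the following two conditions.
\begin{description}
\item[(G1)] For all $j$ and all $\xi\in\F^k$ with $|\xi|\le L^2$,
\[
\sum_{i\in B_0\setminus\{j\}}\psi_{ij}(W_i\xi^*)^2\ge c_1n(|\xi|^2\wedge1)-N^{\gamma/2}.
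\]
\item[(G2)] Let $B\supset B_0$ with $|B|\le2n$, and let $t\in\F^{B\times k}$ with $|t|\le L$. Then at least one of the following holds.
\begin{enumerate}
\item[(I)] There is $A\in\F^{k\times k}$ with $\max_{i\in B}|t_i-W_iA|\le K^2\vartheta$.
\item[(II)] At least $M/5$ indices $j\in J\setminus B$ satisfy $\max_{i\in B}\psi_{ij}(t_iW_j^*+W_i\xi^*)\ge\vartheta$ for all $|\xi|\le L$.
\end{enumerate}
\end{description}

\begin{proof}[Proof of Lemma \ref{rough}(i)]
In law, $\sqrt N\,OV$ equals $\widehat WR$, where $\widehat W$ has independent standard Gaussian entries and $R\in\F^{k\times k}$ satisfies $\|R-1\|\le1/10$ with very high probability. The matrix $R$ can be absorbed into $t$, $\xi$ and $A$. So it suffices to treat Gaussian $W$, provided that we double the ranges of $t$ and $\xi$ and halve the bound in (I). The bound on $\max_j|W_j|$ is clear.

For (G1), note that
\[
\E\,\psi_{ij}(W_i\xi^*)^2=\E\bigl[1-\exp(-|x-x'|^2|\xi|^2/(2\beta))\bigr]\ge c(|\xi|^2\wedge1).
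\]
A sum $S$ of independent $[0,1]$-valued variables satisfies $\P(S\le\E S/2-y)\le\me^{-y}$. Now take a union bound over $j$ and over an $N^{-2}$-net of values of $\xi$.

For (G2), fix $B$, and condition on rows $(W_i)_{i\in B}$ that are bounded by $K$ and satisfy (G1). Fix $t$ such that $\max_i|t_i-W_iA|>K^2\vartheta/4$ for every $A$. For $j\in J\setminus B$ let
\[
\mathcal A_j:=\Bigl\{w\in\F^k:\ \max_{i\in B}\psi_{ij}(t_iw^*+W_i\xi^*)\le2\vartheta\text{ for some }|\xi|\le2L\Bigr\}.
\]
We claim that $\P(W_j\in\mathcal A_j)\le3/5$. Given the claim, independence shows that $W_j\notin\mathcal A_j$ for at least $M/5$ indices $j$, except with probability $\me^{-cM}$. There are $\me^{O(n\log N)}$ choices of $B$ and of $t$ in an $N^{-2}$-net, so a union bound gives (G2).

Suppose that the claim fails. We argue as in Steinhaus' theorem on difference sets. If $|w|\le c$, the sets $\mathcal A_j$ and $\mathcal A_j+w$ have Gaussian measures adding up to more than one, so they intersect. By subadditivity there is $\xi(w)$ with $|\xi(w)|\le4L$ and
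\[
\psi_{ij}\bigl(t_iw^*+W_i\xi(w)^*\bigr)\le4\vartheta\qquad(i\in B).
\]
Fix such a $w$ and put $\xi_r:=\xi(2^{-r}w)$. Subadditivity gives $\psi_{ij}(W_i(2\xi_{r+1}-\xi_r)^*)\le12\vartheta$ for all $i\in B$. By (G1), $|2\xi_{r+1}-\xi_r|\le C\vartheta$, and therefore $|\xi_r-2^{-r}\xi_0|\le C\vartheta$.

Hence $z_i:=t_iw^*+W_i\xi_0^*$ satisfies $\psi_{ij}(2^{-r}z_i)\le CK\vartheta$ for every $r\ge0$. By the lower bound in \eqref{psi}, this forces $|z_i|\le CK\vartheta$. Letting $w$ run through $c$ times the standard basis of $\F^k$, we obtain the columns of a matrix $A$ with $\max_i|t_i-W_iA|\le CK\vartheta$. This contradicts the choice of $t$.
\end{proof}

\subsection{Fourier analysis on a block: case (b)}

Here $X$ stands for $X_s$ or a frozen version of it, and $\Psi:=\partial_{f_1}\cdots\partial_{f_p}\Phi$. The characteristic function of an unfrozen off-diagonal entry is bounded in modulus by $|\varphi_{ij}(\sqrt{1-s}\,\theta)|$. We apply (G1) and (G2) to frequencies multiplied by $\sqrt{1-s}$, and we suppress this factor, which affects only constants.

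\medskip\noindent
{\bf Step 1: conditioning.}
Let $I$ be the set of endpoints of $e_1,\dots,e_m$ and of the frozen entry, and let $B:=B_0\cup I$. Call $x_{ij}$ \emph{active} if $i\in B$ and $j\in J\setminus B$, or if $i<j$ both lie in $B_0\setminus I$. Let $H^\circ$ be $H$ with the active entries and their conjugates set to zero.

With a negligible error we restrict to the event that $H^\circ$ is stable and all active entries are bounded by $K$. We condition on this event and on $H^\circ$. The active entries remain independent, and their characteristic functions change by at most $N^{-100}$, which is harmless below. We now have $\|H-H^\circ\|_1\le N^{-1/4}$, the matrix $H$ is regular, and $|Y_j|\le N^2$ for all $j$.

\medskip\noindent
{\bf Step 2: low frequencies.}
Write $\delta=\int\hat\delta(t)\me^{\ii\ip tY}\dd t$. Then $D_e$ is the Fourier multiplier $\ii\theta_e(t)$, where $\theta_e(t):=\ip t{T_eW}$. Split
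\[
D_{e_1}\cdots D_{e_m}\delta=\delta_{\rm low}+\delta_{\rm high},
\]
where $\delta_{\rm low}$ carries the additional multiplier $\prod_r\chi(\theta_{e_r}/\nu)$. For a fixed Schwartz function $g$ we have
\[
\delta_{\rm low}=\int\delta\Bigl(Y+\sum_ry_rT_{e_r}W\Bigr)\prod_r\nu^2g(\nu y_r)\,\dd y .
\]
The shifted argument is the variable $Y$ of the matrix $X+\sum_ry_rT_{e_r}$. By Lemma \ref{kernel}(i) and (ii), the region $|y|\le K/\nu$ therefore contributes $O(\nu^m\zeta^p)$ to $\int|\delta_{\rm low}\Psi|$.

For arbitrary $y$, the shifted $\delta$ is bounded by
\begin{equation}\label{crude}
N^C\prod_{j\in I}\mathbf 1(|Y_j|\le N^2)\prod_{j\notin I}\delta_1(Y_j).
\end{equation}
Since $\|\delta_1^\sharp\|_{L^1}\le1+CN^{-2}$, Lemma \ref{kernel}(iii) and the decay of $g$ show that the region $|y|>K/\nu$ is negligible. It remains to prove that $\E[\delta_{\rm high}\Psi]$ is negligible on $\cG$.

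\medskip\noindent
{\bf Step 3: reduction to monomials.}
Expand $\Psi$ about $H^\circ$ to order $\ell$ in the active entries. By Lemma \ref{kernel}(ii), all coefficients are $O(\wt\Phi(H))$, for all permitted values of the active entries, and the remainder is $O(N^{-\ell/4}\wt\Phi(H))$. The function $\delta_{\rm high}$ is also bounded by \eqref{crude}, with $C$ independent of $\ell$. So by Lemma \ref{kernel}(iii) the remainder can be made smaller in $L^1$ than any given power of $N$. There are polynomially many monomials, and it suffices to treat one of them, $\mathfrak m$.

Take the Fourier transform in the rows in $B$ only:
\[
\delta_{\rm high}=\int_{\F^{B\times k}}h(t)\,\me^{\ii\ip t{Y_B}}\,\dd t\;\prod_{j\notin B}\delta_1(Y_j).
\]
Uniformly on $\Omega_0$ we have $\int|h|\le N^{Cn}$ and $\int_{|t|>L}|h|\le\me^{-N}$. For $i,j\in B$ put $\theta_{ij}:=t_iW_j^*+W_it_j^*$. On the support of $h$ we have $|\theta_{ij}|\ge\nu$ for some $i,j\in I$.

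Let $J':=J\setminus B$. We shall show that, for $\omega\in\cG$ and for $t$ in the support of $h$ with $|t|\le L$,
\begin{equation}\label{goal}
\Bigl|\E\Bigl[\mathfrak m\,\me^{\ii\ip t{Y_B}}\prod_{j\in J'}\delta_1(Y_j)\Bigr]\Bigr|\le\me^{-cN^{18\gamma}}\,\E\Bigl[\prod_{j\in J'}\delta_1(Y_j)+\prod_{j\in J'}\kappa_j(Y_j)\Bigr].
\end{equation}
Here the $\kappa_j$ do not depend on $\omega$ or $t$, and $\|\kappa_j^\sharp\|_{L^1}\le1+CK^2\tau$.

This suffices. Indeed, multiply \eqref{goal} by the coefficient of $\mathfrak m$ and by the factors $\delta_1(Y_j)$, $j\notin B\cup J'$, none of which depends on the active entries. Bound the coefficient by $C\wt\Phi(H)$ inside the expectation, insert $\mathbf 1(|Y_j|\le N^2)$ for $j\in B$, and apply Lemma \ref{kernel}(iii). After integration over $t$ the result is at most
\[
\exp\bigl(-cN^{18\gamma}+Cn\log N+CMK^2\tau\bigr)\le\me^{-N^\gamma}.
\]
The region $|t|>L$ is bounded in the same way, using $\int_{|t|>L}|h|\le\me^{-N}$.

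\medskip\noindent
{\bf Step 4: proof of \eqref{goal} in case (I).}
Put $S:=A+A^*$. For $i,j\in B$ we have $\theta_{ij}=W_i(W_jS)^*+O(K^3\vartheta)$, and hence $\|S\|\ge c\nu/K^2$. By (G1) and \eqref{psi}, for each unit vector $\xi$ some $i\in B_0$ satisfies $|W_i\xi^*|\ge c$. It follows that $\|A\|\le CL$. Applying (G1) and \eqref{psi} along a top eigenvector of $S$, we also get
\[
\sum_{j\in B_0}\bigl(|W_jS|^2\wedge1\bigr)\ge cn\nu^2/K^4 .
\]
Now use (G1) with $\xi=W_jS$ and sum over $j$. This gives
\[
\sum_{i\ne j\in B_0}\psi_{ij}(\theta_{ij})^2\ge cn^2\nu^2K^{-4}-Cn^2K^6\vartheta^2-nN^{\gamma/2}\ge N^{31\gamma}.
\]
Omitting the pairs that meet $I$ or occur in $\mathfrak m$ changes the sum by $O(n)$. Each remaining entry $x_{ij}$ enters the left-hand side of \eqref{goal} only through the phase $\re(\bar x_{ij}\theta_{ij})$. Taking the expectation over these entries and using \eqref{psi} proves \eqref{goal}.

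\medskip\noindent
{\bf Step 5: proof of \eqref{goal} in case (II).}
The expectation factorizes over the columns $j\in J'$ and the active entries inside $B_0$. The latter contribute at most $CK^\ell$. For the boundedly many columns that occur in $\mathfrak m$, we take absolute values and set $\kappa_j:=\delta_1$. Every other column contributes a factor of modulus $|\mathcal I_j|$, where
\[
\mathcal I_j:=\E\Bigl[\exp\Bigl(\ii\sum_{i\in B}\re(\bar x_{ij}t_iW_j^*)\Bigr)\delta_1(Y_j)\Bigr].
\]
Write $\delta_1(y)=\int\hat\delta_1(\xi)\me^{\ii\ip\xi y}\dd\xi$. The entry $x_{ij}$ then has frequency $\theta_i(\xi):=t_iW_j^*+W_i\xi^*$. Let $\xi_j$ minimize $\sum_{i\in B}\psi_{ij}(\theta_i(\xi))^2$ over $|\xi|\le L$. We insert the partition $1=m_0+m_1+m_2$, evaluated at $\xi-\xi_j$, where
\[
m_0(\xi):=\me^{-|\xi|^2/(2\tau^2)},\qquad m_1(\xi):=(1-m_0(\xi))\,\chi(|\xi|/\tau').
\]
Let $k_0$ and $k_1$ be the convolution kernels of $m_0$ and $m_1$. Put $\mathcal K_r(y):=r^{\beta k}(1+r|y|)^{-\beta k-1}$, so that $\|\mathcal K_r\|_{L^1}\le C$.

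On the support of $m_2$ we have $|\xi-\xi_j|\ge\tau'$. For $|\xi|\le L$, minimality, subadditivity and (G1) give
\[
\sum_{i\in B}\psi_{ij}(\theta_i(\xi))^2\ge\frac14\sum_{i\in B}\psi_{ij}\bigl(W_i(\xi-\xi_j)^*\bigr)^2\ge cN^\gamma .
\]
For $|\xi|>L$ we use the decay of $\hat\delta_1$. So $m_2$ contributes at most $\me^{-N^{\gamma/2}}$ to $\mathcal I_j$.

The multiplier $m_1$ is supported in $|\xi|\le2\tau'$, and its derivatives of order $r$ are $O((\tau'/\tau)^2\tau'^{-r})$. Hence $|k_1|\le C(\tau'/\tau)^2\mathcal K_{\tau'}\le C\tau\mathcal K_{\tau'}$. So $m_1$ contributes at most $C\tau\,\E(\delta_1*\mathcal K_{\tau'})(Y_j)$.

The kernel $k_0$ is a Gaussian probability density of width $1/\tau$. The contribution of $m_0$ is bounded by
\[
\int\delta_1(z)\,\Bigl|\E\Bigl[\exp\Bigl(\ii\sum_{i\in B}\re(\bar x_{ij}\theta_i(\xi_j))\Bigr)k_0(Y_j-z)\Bigr]\Bigr|\,\dd z .
\]
Fix $i\in B$, and replace $x_{ij}$ by an independent copy in the argument of $k_0$ only. This moves the argument by at most $2K^2$. It therefore changes $k_0$ by $O(K^2\tau)\,\mathcal K_\tau(Y_j-z)$. After the replacement, the expectation over $x_{ij}$ in the phase factors out. If $j$ is one of the indices in (II), we can choose $i$ so that this factor has modulus at most $1-\vartheta^2/4$. Otherwise we bound it by $1$.

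Altogether, define
\[
\kappa_j:=\delta_1*\bigl(k_0+CK^2\tau\mathcal K_\tau+C\tau\mathcal K_{\tau'}\bigr)+2\me^{-N^{\gamma/2}}\mathbf 1(|\cdot|\le N^2),
\]
which satisfies $\|\kappa_j^\sharp\|_{L^1}\le1+CK^2\tau$. We have shown that $|\mathcal I_j|\le\E\kappa_j(Y_j)$ for every column not occurring in $\mathfrak m$, and that $|\mathcal I_j|\le(1-\vartheta^2/4)\,\E\kappa_j(Y_j)$ for at least $M/6$ of them. Since $M\vartheta^2\ge cN^{18\gamma}$, this proves \eqref{goal}, and hence Lemma \ref{rough}. \qed

\section{Extension to total variation: proof of Theorem \ref{t2}}

Let $r:=N^{-C_2}$. For $C_2$ large enough, the assumption on the densities gives $d_{\rm TV}(X,X+r\Gamma)\le1/N$. After rescaling, $X':=X+r\Gamma$ satisfies Definition \ref{def:wigner}. So it suffices to consider the frame $U$ of $X'$.

Let $O$ be independent and uniformly distributed in the geodesic ball of radius $r_1:=r/N^3$ about the identity in $\mathrm{SO}(N)$ or $\mathrm U(N)$. Given $X$ and $O$, the matrices $X'$ and $OX'O^*$ are Gaussian with the same covariance. Therefore
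\[
d_{\rm TV}(U,OU)\le d_{\rm TV}(X',OX'O^*)\le Cr^{-1}\,\E|OXO^*-X|\le1/N .
\]

Now take the coupling of Theorem \ref{t1} with $D=C_2+10$, independent of $O$. Outside an event of probability $N^{-c_0}$ we have $U'=O'U$, where $O'$ is at distance at most $r_2:=CN^{-D}$ from the identity. The group has nonnegative Ricci curvature and dimension at most $N^2$. By the Bishop--Gromov inequality, for fixed $O'$,
\[
d_{\rm TV}(O,OO')\le1-(1-r_2/r_1)^{N^2}\le1/N .
\]
Hence $d_{\rm TV}(OU,OU')\le N^{-c_0}+1/N$. Since $OU'$ is a Haar frame, the theorem follows. \qed

\end{document}
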